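# The Painlevé property excludes chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an analytic vector field whose solutions are meromorphic functions of complex time has zero topological entropy on every compact invariant set. No assumption is made on the dimension, on a Hamiltonian structure, or on the growth of the solutions. More generally, for an ergodic measure of positive entropy, the Riemann surface of almost every trajectory has a Green function. A chaotic solution therefore has infinitely many branches or a singular set of positive capacity. We also prove that if the trajectories of a real-analytic flow on an $n$-manifold are meromorphic in a strip of width $w$, then its entropy is at most $(n-1)\pi/(2w)$. Equality occurs in every odd dimension $n\ge 3$.

## 1. Introduction

Hu and Yan [HY] prove that a system passes the Painlevé test exactly when its movable poles can be resolved by a triangular change of variables. They stress that this result is local. The global belief behind the test goes back to Kowalevskaya: a system whose solutions have only poles in complex time should have regular motion in real time.

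Regularity cannot mean the existence of algebraic first integrals, since the first Painlevé equation has none. We prove the belief when regularity means zero entropy.

Throughout, $\phi^t$ is the flow of a vector field $X$, and $\Lambda$ is a compact set invariant under $\phi^t$ for real $t$. An *ergodic measure* is an ergodic invariant Borel probability measure for this real flow on $\Lambda$. The entropies $h_\mu$ and $h_{\rm top}$ are those of $\phi^1$.

### 1.1. Main results

**Theorem 1.** *Let $X$ be a holomorphic vector field on an open set $U\subset\mathbb C^n$, and let $\Lambda\subset U$ be a compact invariant set. If every solution starting in $\Lambda$ extends meromorphically to $\mathbb C$, then $h_{\rm top}(\Lambda)=0$.*

*The same conclusion holds if each such solution continues meromorphically, with finitely many branches, along all paths avoiding a closed set of logarithmic capacity zero. That set and the number of branches may depend on the solution.*

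This covers polynomial, rational and complexified real-analytic systems. The second part allows essential singularities and branch points.

Theorem 1 follows from a statement that does not involve the time parameter. The germs of irreducible analytic curves in $\mathbb P^N$ form a disconnected Riemann surface, with normalizations as charts; this is Weierstrass's construction of complete analytic continuation. It maps holomorphically to $\mathbb P^N$, and every nonconstant holomorphic map from a connected Riemann surface to $\mathbb P^N$ lifts to it. If $X(x)\neq0$, let $\mathcal L_x$ be the component containing the germ of the complex trajectory through $x$.

A connected Riemann surface is *parabolic* if every subharmonic function on it that is bounded above is constant. Equivalently, it has no Green function. Compact surfaces count as parabolic.

**Theorem 2.** *Let $X$ be a holomorphic vector field on a locally closed complex submanifold $M\subset\mathbb P^N$. Let $\mu$ be an ergodic measure on a compact invariant set $\Lambda\subset M$. If $h_\mu>0$, then $\mathcal L_x$ is not parabolic for $\mu$-almost every $x$.*

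In particular, no change of the independent variable can give a chaotic system the Painlevé property. Also, holomorphic actions of $\mathbb C$ on Stein or quasi-projective manifolds have zero entropy on compact invariant sets.

The next theorem says how close to the real axis the non-polar singularities must come.

**Theorem 3.** *Let $X$ be a real-analytic vector field on a real-analytic submanifold $M\subset\mathbb C^N$ of real dimension $n$, for example an open subset of $\mathbb R^n$. Let $\mu$ be an ergodic measure on a compact invariant set. Let*
$$S=\{-a<\operatorname{Im}t<b\},\qquad a,b\in(0,\infty],\qquad w=a+b.$$
*Suppose that $t\mapsto\phi^tx$ extends meromorphically to $S$ for a set of $x$ that is not $\mu$-null. Then*
$$h_\mu\le\frac{(n-1)\pi}{2w}.$$
*For every odd $n\geq3$ there is an example with equality and $h_\mu>0$.*

Nothing is assumed about the number of poles or the size of the solutions in $S$. Section 5 shows that the hypotheses cannot be much weakened, and Section 6 gives applications.

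These are theorems about the Painlevé property. The local test alone does not suffice: adjoining $u'=u^2$ to any chaotic polynomial system produces a principal balance in the sense of [HY].

### 1.2. Previous results

* Adler and van Moerbeke [AM] relate Painlevé analysis to algebraic complete integrability. Ercolani and Siggia [ES], and then [HY], study the completion of phase space.
* Ziglin [Z] shows that suitable branching of solutions obstructs first integrals. This is the opposite direction to ours.
* Goriely and Tabor [GT] relate homoclinic intersections to local multivaluedness in nearly integrable systems, through the Melnikov vector. Natural boundaries and infinite branching have been observed numerically in chaotic systems [CTW, BDP].
* In complex dimension two there are classification theorems for complete and semicomplete vector fields [Br, GR]. In higher dimension, Rebelo and Reis [RR] show that an algebraic vector field with meromorphic solutions is Liouvillian integrable on each invariant analytic surface not contained in the singular set of its foliation. This does not control the dynamics off such surfaces.
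* For geodesic flows, Chen [C] proves rational ellipticity of simply connected manifolds with an entire Grauert tube. That hypothesis makes all geodesics entire curves in a Stein manifold.
* Analytic Liouville integrability was recently shown to imply zero entropy [CJ, LLZ]. Those theorems assume a complete family of commuting first integrals.

To my knowledge, Theorem 1 is new even for polynomial vector fields with entire solutions, and Theorems 2 and 3 are new.

### 1.3. Method

Analytic continuation lets us predict an orbit for time $T$ using polynomials of controlled degree in the initial condition. Such polynomials have few sign patterns, so there are few distinguishable orbits.

The ingredients have classical sources. Bounding entropy by degree is Gromov's idea [G]. Auxiliary polynomials on parabolic leaves come from transcendence theory, as in Bost [Bo]. Conformal resummation of a trajectory goes back to Poincaré and Sundman. The treatment of poles in Section 4 adapts de Montessus de Ballore's argument for Padé approximants.

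## 2. Tools

If $\mu$ is ergodic for the flow, it is ergodic for $\phi^\tau$ for all but countably many $\tau$ [PS]. The theorems are invariant under rescaling time by a positive constant, so we assume that $\phi^1$ is ergodic.

If $E$ is an invariant set that is not null, then **every Borel set $G\supset E$ has full measure**. Indeed, $\bigcap_{j\in\mathbb Z}\phi^jG$ is an invariant Borel set containing $E$.

**Lemma 2.1.** *Suppose that, along a sequence $T\to\infty$, there are sets $A_T$ with $\inf\mu(A_T)>0$ and real intervals $I_T$ with $|I_T|\to\infty$. Suppose $A_T$ is divided into $N_T$ classes, and orbits in the same class stay within distance $o(1)$ of each other throughout $I_T$, uniformly over classes. Then*
$$h_\mu\le\limsup\frac{\log N_T}{|I_T|}.$$

This is immediate from Katok's entropy formula [K, Theorem 1.1], which computes $h_\mu$ from the number of Bowen balls needed to cover a set of any fixed measure in $(0,1)$.

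**Lemma 2.2** (Warren [W], Pollack–Roy [PR]). *Any $K$ real polynomials of degree at most $\Delta$ on $\mathbb R^d$ realize at most $(C_dK\Delta)^d$ sign vectors in $\{-,0,+\}^K$.*

For a polynomial $Q$, let $\|Q\|$ be the Euclidean norm of its coefficient vector. Let $\mathbb D$ be the unit disc.

**Lemma 2.3.** *Let $Q$ be a polynomial in one variable of degree at most $D$. In any $\varrho$-separated subset of $\overline{\mathbb D}$, at most $D$ points satisfy*
$$|Q(\zeta)|<\frac{\|Q\|(\varrho/2)^D}{D+1}.$$

*Proof.* Otherwise interpolate $Q$ at $D+1$ such points. The coefficients of each Lagrange basis polynomial have $\ell^1$ norm at most $(2/\varrho)^D$. This gives $\|Q\|<\|Q\|$. ∎

The next lemma selects approximate kernel vectors by formulas of low degree, even where the rank of the matrix jumps.

**Lemma 2.4.** *Let $A(\xi)$ be a matrix with $\nu$ columns and fewer than $\nu$ rows. Suppose its entries are holomorphic and bounded by $e^B$ on $(2\mathbb D)^d$, where $B\ge1$ and $e^B\geq2\nu$. Then there are maps $p_1,\dots,p_\nu:\mathbb C^d\to\mathbb C^\nu$ with the following properties.*

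1. *Their components are quotients of polynomials in $(\operatorname{Re}\xi,\operatorname{Im}\xi)$ of degree at most $12\nu B$, with a common denominator that is everywhere positive.*
2. *For $\xi\in\overline{\mathbb D}^d$ and every $l$, we have $\|p_l(\xi)\|\le1$ and $\|A(\xi)p_l(\xi)\|\le e^{-B}$.*
3. *For each $\xi$, some $l$ satisfies $\|p_l(\xi)\|\geq1/\nu$.*

*Proof.* Let $\tilde A$ be the Taylor polynomial of $A$ of total degree $\lceil5B\rceil\le6B$. Cauchy's estimates on lines through $0$ show that each entry of $A-\tilde A$ is at most $e^B2^{-5B}\le e^{-2B}$ on $\overline{\mathbb D}^d$. Hence $\|A-\tilde A\|\le\eta/2$ there, where $\eta=e^{-B}$.

Let $p_l$ be the columns of
$$R=\eta^2(\tilde A^*\tilde A+\eta^2I)^{-1}.$$
Cramer's rule gives (1). We have $0\le R\le I$ and
$$\|\tilde AR\|\le\sup_{\lambda\geq0}\frac{\eta^2\lambda}{\lambda^2+\eta^2}=\frac\eta2,$$
which gives (2). Since $\ker\tilde A\neq0$, the matrix $R$ has eigenvalue $1$. So $\operatorname{tr}R\geq1$, which gives (3). ∎

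In Sections 3 and 4, $C$ denotes constants independent of $T$ and of the orbit. They may depend on parameters fixed before $T$, and $T$ is always sufficiently large.

## 3. Proof of Theorems 1 and 2

Suppose that the invariant set
$$E=\{x\in\Lambda: X(x)\ne0,\ \mathcal L_x\text{ is parabolic}\}$$
is not null. We show that $h_\mu=0$.

### Step 1. Normalizations

Put $n=\dim_{\mathbb C}M$ and fix a Riemannian metric on $M$. Choose $x_0\in\operatorname{supp}\mu$ with $X(x_0)\neq0$. Choose affine coordinates $z=(z_1,\dots,z_N)$ centred at $x_0$ such that $z_1,\dots,z_n$ are local coordinates on $M$ and $(Xz_1)(x_0)\neq0$. Let $W\Subset M$ be a small coordinate polydisc about $x_0$ on which $\|z\|<1$.

Replace $X$ by a small positive multiple, keeping $\phi^1$ ergodic. We can then arrange the following.

* The complex flow $\phi^tx$ is defined and holomorphic for $|t|<5$ and $x$ near $\Lambda\cup\overline W$.
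* There is a coordinate polydisc $V$ centred at $x_0$ with $\phi^t(2V)\subset W$ for $|t|\le2$.
* There is $r\in(0,1)$ such that
$$\text{for all }x\in V,\ c\in[0,r]\text{ there is }s\in\overline{\mathbb D}\text{ with }z_1(\phi^sx)=c.\tag{3.1}$$

The last property follows from Rouché's theorem after shrinking $V$, since $z_1(\phi^sx_0)$ has a simple zero at $s=0$.

For $x\in\Lambda$, the trajectory $u_x(t)=\phi^tx$ extends holomorphically to $|\operatorname{Im}t|<5$. Its derivative on $|\operatorname{Im}t|\le4$ is bounded uniformly in $x$.

### Step 2. Propagation of smallness

Let $\mathcal V$ be the family of functions
$$v=\frac1D\log|P(z)|-\frac12\log(1+\|z\|^2),\qquad D\ge1,\quad\deg P\le D,\quad 0<\|P\|\le1.$$
Each extends to a continuous map $\mathbb P^N\to[-\infty,0]$. Locally it becomes plurisubharmonic when a Fubini–Study potential is added, and that potential does not depend on $v$. Put
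$$m_v(x)=-\max_{0\le t\le1}v(\phi^tx)\in[0,\infty].$$

**Lemma 3.1.**

(a) *There are $\theta_0\in(0,1)$ and $C_0$ such that $v(u_x(t))\le-\theta_0m_v(x)+C_0$ for all $x\in\Lambda$, $v\in\mathcal V$ and $|t|\le2$. In particular, $m_v(\phi^1x)\geq\theta_0m_v(x)-C_0$.*

(b) *For each $x\in E$ and $\theta\in(0,1)$ there is $C_1$ such that*
$$m_v(\phi^1x)\geq\theta\, m_v(x)-C_1\qquad\text{for all }v\in\mathcal V.\tag{3.2}$$

*Proof.* (a) For a constant $c$ independent of $x$ and $v$, the function $v(u_x(t))+c(|t|^2-16)$ is subharmonic (or identically $-\infty$) on $|t|<4$. It is nonpositive there, and at most $-m_v(x)$ on $[0,1]$. Apply the two-constants theorem.

(b) Suppose not. Then there are $v_j\in\mathcal V$ with $m_{v_j}(\phi^1x)<\theta m_j-j$, where $m_j=m_{v_j}(x)$. By (a), $m_j$ is finite. Also $m_j\to\infty$.

Let $g_j$ be the pullback of $v_j/m_j$ to $\mathcal L_x$. Let $K,K'\subset\mathcal L_x$ be the lifts of the orbit segments with $t\in[0,1]$ and $t\in[1,2]$. Then
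$$g_j\le0,\qquad \max_Kg_j=-1,\qquad\max_{K'}g_j>-\theta.$$
Locally, $g_j$ becomes subharmonic on adding a fixed smooth function divided by $m_j$.

We use the standard compactness theorem for subharmonic functions [H, Chapter III]. Since $g_j$ does not tend to $-\infty$ locally uniformly, a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $g\le0$. Along this subsequence, $\limsup\max_{K'}g_j\le\max_{K'}g$, and $\limsup g_j=g$ outside a polar set.

By parabolicity, $g$ is constant. The first of these two facts gives $g\geq-\theta$. The second gives $g\le-1$, because $K$ contains an arc and so is not polar. This is a contradiction. ∎

Fix an integer $k\geq1$ and $\varepsilon>0$, and put $\theta=e^{-\varepsilon/2}$. The set $G(C_1)$ of $x\in\Lambda$ satisfying (3.2) is closed. These sets increase with $C_1$, and their union contains $E$, so it has full measure. Choose $C_1\geq C_0$ so that $G=G(C_1)$ satisfies
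$$\mu(\Lambda\setminus G)\log(1/\theta_0)<\varepsilon/2.$$

For an integer $T$, let $A_T$ be the set of $x\in V\cap\Lambda$ such that:

* $\#\{0\le j<T:\phi^jx\notin G\}\cdot\log(1/\theta_0)\le\varepsilon T/2$;
* for each $0\le i<k$, there is an integer $j_i\in[iT/k,(i+1)T/k)$ with $\phi^{j_i}x\in V$. We take $j_0=0$.

Birkhoff's theorem gives $\mu(A_T)\to\mu(V)>0$. For $x\in A_T$, iterate (3.2) at visits to $G$ and part (a) at the other times. This gives
$$m_v(\phi^jx)\geq e^{-\varepsilon T}m_v(x)-C_1T\qquad(0\le j\le T,\ v\in\mathcal V).\tag{3.3}$$

### Step 3. Algebraic curves that follow the orbit

Set
$$D=\lceil e^{2\varepsilon T}\rceil,\qquad \nu=\binom{D+2}2,\qquad \eta=e^{-DT^2}.$$
Fix $b\in\{2,\dots,n\}$. For $x\in2V$, consider the linear map sending a polynomial $P$ of degree at most $D$ in two variables to the first $\nu-1$ Taylor coefficients at $t=0$ of
$$F(t)=P\bigl(z_1(\phi^tx),z_b(\phi^tx)\bigr).$$
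Its matrix entries are holomorphic in $x\in2V$ and bounded by $1$. Apply Lemma 2.4 with $B=D^2$.

For each $x\in A_T$, one of the $\nu$ resulting formulas gives a polynomial $P_{x,b}$ with $1/\nu\le\|P_{x,b}\|\le1$. Each formula has degree at most $12D^4$ in the $2n$ real coordinates of $x$.

For $P=P_{x,b}$ we have $|F|\le\sqrt\nu$ on $|t|\le2$. Hence
$$|F(t)|\le\sqrt\nu\,\bigl(e^{-D^2}+2^{2-\nu}\bigr)\le e^{-D^2/4}\qquad(|t|\le1).$$
The function $v\in\mathcal V$ associated with $P_{x,b}(z_1,z_b)$ thus has $m_v(x)\geq D/4$. By (3.3) and Lemma 3.1(a), for $|s|\le1$,
$$v(u_x(j_i+s))\le-\theta_0\bigl(e^{\varepsilon T}/4-C_1T\bigr)+C_0\le-T^2-1.$$
These points lie in $W$, so
$$|P_{x,b}(z_1,z_b)|\le\eta\quad\text{at }u_x(j_i+s),\qquad 0\le i<k,\ |s|\le1.\tag{3.4}$$

We now cut by a hyperplane $z_1=c$. Write $P_{x,b}=\sum_l p_l(z_1)z_b^l$. Some $p_l$ has norm at least $1/(\nu\sqrt{D+1})$. By Lemma 2.3, $|p_l(c)|\geq e^{-CDT}$ for all but at most $D$ of the $nD+1$ numbers
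$$c\in\{0,\ r/(nD),\ 2r/(nD),\dots,r\}.$$
So one value of $c$ works for all $b$. For this value, put $Q_b(\zeta)=P_{x,b}(c,\zeta)$.

By (3.1), there are $s_i\in\overline{\mathbb D}$ such that $y_i=u_x(j_i+s_i)$ satisfies $z_1(y_i)=c$. By (3.4),
$$\|Q_b\|\geq e^{-CDT},\qquad |Q_b(z_b(y_i))|\le\eta.\tag{3.5}$$

### Step 4. Short lists of possible positions

By Gronwall's inequality there is $L\geq1$ such that a real orbit separates from an orbit in $\Lambda$ by a factor at most $e^{Lt}$ in time $t\ge0$, as long as their distance remains small. Put
$$\rho=e^{-3LT/k},\qquad\mathcal G=\rho\,\mathbb Z[\sqrt{-1}]\cap\overline{\mathbb D}.$$
For $\zeta\in\mathcal G$, write $Q_b(\zeta+h)=\sum_l q_lh^l$. Call $\zeta$ *marked for $b$* if
$$|q_0|^2\le2\eta^2+\sum_{l\geq1}|q_l|^2(4\rho)^{2l}.\tag{3.6}$$

**Lemma 3.2.** *Each $z_b(y_i)$ is within $2\rho$ of a point marked for $b$. At most $D^4$ points are marked for $b$.*

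*Proof.* Write $z_b(y_i)=\zeta+h$ with $\zeta\in\mathcal G$ and $|h|\le2\rho$. By (3.5) and the Cauchy–Schwarz inequality,
$$|q_0|\le\eta+\sum_{l\ge1}|q_l|(4\rho)^l2^{-l}\le\eta+\Bigl(\tfrac13\sum_{l\ge1}|q_l|^2(4\rho)^{2l}\Bigr)^{1/2}.$$
This implies (3.6).

At most $D(16D+1)^2$ grid points lie within $8D\rho$ of a zero of $Q_b$. At any other grid point, factoring $Q_b$ gives
$$|q_l|\le|q_0|\binom Dl(8D\rho)^{-l}\le|q_0|(8\rho)^{-l}.$$
The sum in (3.6) is then at most $|q_0|^2/3$. If such a point is marked, it satisfies $|Q_b(\zeta)|^2\le3\eta^2$. Since $\sqrt3\,\eta<\|Q_b\|(\rho/2)^D/(D+1)$ for large $T$, Lemma 2.3 allows at most $D$ such points. ∎

### Step 5. Counting

Record the following data for $x\in A_T$.

1. The indices of the formulas used for the $P_{x,b}$, and the value of $c$. There are at most $D^{2n}$ possibilities.
2. The sets of marked points. Given item 1, clearing denominators turns (3.6) into a polynomial inequality in $x$ of degree at most $24D^4$. There are at most $C\rho^{-2}$ such inequalities. By Lemma 2.2 there are at most $(CD^4\rho^{-2})^{2n}$ possibilities.
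3. The integers $j_i$, and the numbers $s_i$ to precision $1/T$. There are at most $(CT^3)^k$ possibilities.
4. For each $i$ and $b$, a marked point within $2\rho$ of $z_b(y_i)$. Given item 2, there are at most $D^{4nk}$ possibilities.

Suppose $x$ and $x'$ have the same data. Then $d(y_i,y_i')\le C\rho$. Applying $\phi^{-s_i}$, which is uniformly Lipschitz on $W$, gives
$$d\bigl(u_x(j_i),\,u_{x'}(j_i+s_i'-s_i)\bigr)\le C\rho.$$
Flow for real time $0\le t\le2T/k$, and use $|s_i'-s_i|\le C/T$. We obtain
$$d\bigl(\phi^{j_i+t}x,\phi^{j_i+t}x'\bigr)\le C\rho\, e^{2LT/k}+C/T=o(1).$$
The intervals $[j_i,j_i+2T/k]$ cover $[0,T]$. Lemma 2.1 therefore gives
$$h_\mu\le2\varepsilon(10n+4nk)+\frac{12nL}k.$$
Let $\varepsilon\to0$ and then $k\to\infty$. Thus $h_\mu=0$, which proves Theorem 2. ∎

### Proof of Theorem 1

Let $K\subset\mathbb C$ be closed and of capacity zero. Every connected finite covering $\Sigma$ of $\mathbb C\setminus K$ is parabolic. Indeed, given a subharmonic function on $\Sigma$ that is bounded above, its maximum over fibres extends subharmonically across $K$. That extension is constant by Liouville's theorem. So the original function attains its maximum and is constant.

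Under either hypothesis of Theorem 1, a nonconstant solution gives a nonconstant holomorphic map from such a $\Sigma$ to $\mathcal L_x$. A Green function on $\mathcal L_x$, with pole in the image, would pull back to a nonconstant positive superharmonic function on $\Sigma$. Hence $\mathcal L_x$ is parabolic.

By Theorem 2, every ergodic measure on $\Lambda$ has zero entropy. The variational principle gives $h_{\rm top}(\Lambda)=0$. ∎

## 4. Proof of the inequality in Theorem 3

By shrinking $S$ and passing to the limit at the end, we may assume that $a,b$ are finite. We may also assume that the invariant set $E$ of points whose trajectories are meromorphic near $\overline S$ is not null, and that $h_\mu>0$. Put
$$\ell=\pi/w,\qquad d=n-1.$$

Choose a point of $\operatorname{supp}\mu$ where $X\ne0$, and a small real-analytic transversal $\chi:[-1,1]^d\to M$ centred there. By analyticity and compactness, we can choose $\chi$ and $0<\delta<\min(1,a,b)$ so that:

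* the trajectories $u_x(t)=\phi^tx$, $x\in\Lambda$, extend to uniformly bounded holomorphic maps $\{|\operatorname{Im}t|<\delta\}\to\mathbb C^N$;
* $\Phi(\xi,t)=\phi^t\chi(\xi)$ extends to a bounded holomorphic map on $(2\mathbb D)^d\times\delta\mathbb D$.

The flow box $V=\{\phi^s\chi(\xi):\xi\in[-1,1]^d,\ s\in[-\delta/2,\delta/2]\}$ has positive measure.

### Step 1. A small family of time domains

We use hyperbolic metrics of curvature $-1$. The density of the metric of $S$ on its midline is $\ell$.

Fix $\varepsilon>0$, and put $R=S\cap\{0<\operatorname{Re}t<L\}$. For a suitable $L_0$ independent of $L$, the density of $R$ is at most $\ell+\varepsilon/2$ at midline points at distance at least $L_0$ from both ends. This holds because $R$ contains a large hyperbolic disc of $S$ about each such point. Joining $1$ and $L-1$ to this part of the midline costs a length bounded independently of $L$. We can therefore fix $L\geq1/\varepsilon$ with
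$$d_R(1,L-1)+4/\delta\le(\ell+\varepsilon)L.\tag{4.1}$$

For $p\in\mathbb N$, let $G_p$ be the set of $x\in\Lambda$ for which there is a monic polynomial $q$ such that:

* $\deg q\le p$, and the zeros of $q$ lie in $\{|t|\le p,\ |\operatorname{Im}t|\geq\delta\}$;
* $qu_x$ extends holomorphically to $S\cap\{-1<\operatorname{Re}t<L+1\}$, with $\|qu_x\|\le p$ there.

By Montel's theorem $G_p$ is closed. These sets increase and their union contains $E$. Fix $p$ with $\mu(\Lambda\setminus G_p)\le\varepsilon\delta\mu(V)/4$.

Let $T=JL$, where $J$ is a large integer. Call $j\in\{-J,\dots,J-1\}$ *good for $x$* if $\phi^{jL}x\in G_p$. Let $A_T$ be the set of $x\in V\cap\Lambda$ with at most $\varepsilon\delta J$ indices that are not good. Markov's inequality gives $\mu(A_T)\geq\mu(V)/2$.

For $x\in A_T$ put
$$\Omega=\{|\operatorname{Re}t|<T+1,\ |\operatorname{Im}t|<\delta\}\ \cup\bigcup_{j\text{ good}}(jL+R).$$
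There are at most $2^{2J}$ possible domains $\Omega$. Each retracts vertically onto an interval, so it is simply connected. Its diameter is at most $3T$.

Let $\psi:\mathbb D\to\Omega$ be the Riemann map with $\psi(0)=0$ and $\psi'(0)>0$. For $t\in[-T,T]$, put $\zeta_t=\psi^{-1}(t)$.

The hyperbolic density of $\Omega$ on $[-T,T]$ is at most $2/\delta$. So crossing a block $[jL,(j+1)L]$ costs at most $2L/\delta$. By (4.1), crossing a good block costs at most $(\ell+\varepsilon)L$. Hence
$$d_\Omega(0,t)\le(\ell+3\varepsilon)T+2L/\delta\le(\ell+4\varepsilon)T.$$
It follows that
$$|\zeta_t|\le1-2\sigma,\qquad\text{where }\sigma=\tfrac12e^{-(\ell+4\varepsilon)T}.\tag{4.2}$$

We need two distortion estimates for $|\zeta|\le1-\sigma$. First, the Schwarz lemma on the disc of radius $\sigma$ about $\zeta$, and the diameter bound outside that disc, give
$$|\psi(\zeta)-\psi(\zeta')|\le3T\sigma^{-1}|\zeta-\zeta'|\qquad(\zeta'\in\mathbb D).\tag{4.3}$$

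Second, $\psi'(0)\geq\delta$, so Koebe's distortion theorem gives $|\psi'(\zeta)|\geq\delta\sigma/8$. For $\varrho\le\sigma$, the quarter theorem shows that the image of the disc of radius $\varrho$ about $\zeta$ contains the disc of radius $\delta\sigma\varrho/32$ about $\psi(\zeta)$. Taking $\varrho=\sigma|\zeta-\zeta^*|/2$ or $\varrho=\sigma$, we get
$$|\psi(\zeta)-t^*|\geq\frac{\delta\sigma^2}{64}\cdot\begin{cases}|\zeta-\zeta^*|,&t^*=\psi(\zeta^*)\in\Omega,\\1,&t^*\notin\Omega.\end{cases}\tag{4.4}$$

### Step 2. Clearing the poles

Write $x\in A_T$ as $x=\phi^sy$, with $y=\chi(\xi)$ and $|s|\le\delta/2$. For each good $j$, translating the polynomial in the definition of $G_p$ gives a monic $q_j$ of degree at most $p$. It has no zeros in $|\operatorname{Im}t|<\delta$, and $q_ju_y$ is holomorphic and bounded by $p$ on $jL+R$.

Put
$$\beta(\zeta)=\prod\bigl(\zeta-\psi^{-1}(t^*)\bigr),$$
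where $t^*$ runs over the zeros in $\Omega$ of all the $q_j$, with multiplicity. Its degree is at most $g=2Jp=O(T)$.

Let $f$ be one coordinate of $u_y\circ\psi$. Then $\beta f$ is holomorphic on $\mathbb D$. By (4.4),
$$|\beta f|\le2^g\max\bigl\{C,\ p\,(64/(\delta\sigma^2))^p\bigr\}\le e^{CT}\qquad(|\zeta|\le1-\sigma).\tag{4.5}$$
By (4.3),
$$|\beta(\zeta_t)|\geq\bigl(\delta\sigma/(3T)\bigr)^g\geq e^{-CT^2}\qquad(-T\le t\le T).\tag{4.6}$$
The polynomial $\beta$ is used only in estimates. We never need to know how it depends on $x$.

### Step 3. Rational prediction

Put $m=\lceil e^{(\ell+5\varepsilon)T}\rceil$ and $B=Tm$. For fixed $\Omega$, write
$$f(\zeta)=\sum_jc_j(\xi)\zeta^j.$$
This is a coordinate of $\Phi(\xi,\psi(\zeta))$, and $|\psi(\zeta)|\le3T|\zeta|$. So each $c_j$ is holomorphic on $(2\mathbb D)^d$, and
$$|c_j|\le C(3T/\delta)^j\le e^B\qquad(j\le m+g).$$

Consider the linear map sending a polynomial $Q$ of degree at most $g$ to the Taylor coefficients of $Qf$ with indices $m+1,\dots,m+g$. Its matrix has $g$ rows and $g+1$ columns. By Lemma 2.4, one of $g+1$ formulas in $\xi$ gives a polynomial $Q$ with
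$$1/(g+1)\le\|Q\|\le1,$$
for which this vector of coefficients has norm at most $e^{-B}$.

Let $H$ be the Taylor polynomial of $Qf$ of degree $m$. The function $\beta(Qf-H)$ is holomorphic on $\mathbb D$.

Its Taylor coefficients of index at most $m+g$ have total absolute value at most $2^gg\,e^{-B}$. This follows from the choice of $Q$ and $H$, since the coefficients of $\beta$ have $\ell^1$ norm at most $2^g$.

Its coefficients of index $j>m+g$ equal those of $\beta Qf$, because $\deg(\beta H)\le m+g$. By (4.5), they are at most $e^{CT}(1-\sigma)^{-j}$.

Since $(1-2\sigma)/(1-\sigma)\le1-\sigma$, it follows that
$$|\beta(Qf-H)|\le2^gg\,e^{-B}+e^{CT}\sigma^{-1}e^{-m\sigma}\qquad(|\zeta|\le1-2\sigma).\tag{4.7}$$
Here $m\sigma\geq e^{\varepsilon T}/2$, so the right side is doubly exponentially small in $T$.

In the formula for $H$, replace each $c_j(\xi)$ by its Taylor polynomial of degree $\lceil5B\rceil$, and call the result $\tilde H$. As in Lemma 2.4, each replacement has error at most $e^{-2B}$. So $|H-\tilde H|\le(m+1)(g+1)e^{-2B}$ on $\mathbb D$. Combining this with (4.2), (4.6) and (4.7) gives
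$$|Q(\zeta_t)f(\zeta_t)-\tilde H(\zeta_t)|\le e^{-T^4}\qquad(-T\le t\le T).\tag{4.8}$$

For fixed $\Omega$ and a fixed formula, the coefficients of $Q$ and $\tilde H$ are rational functions of $\xi\in\mathbb R^d$. They have degree at most $T^3m$ and a common positive denominator.

### Step 4. Counting

Use the sample times $t\in T^{-2}\mathbb Z\cap[-T,T]$. Call a sample time *reliable* if $|Q(\zeta_t)|\geq e^{-T^3}$.

By (4.3), the points $\zeta_t$ are $\sigma/(3T^3)$-separated. By Lemma 2.3, all but at most $g$ of them satisfy $|Q(\zeta_t)|\geq e^{-CT^2}$. Hence every point of $[-T,T]$ is within $O(1/T)$ of a reliable time. At a reliable time, (4.8) gives
$$|f(\zeta_t)-\tilde H(\zeta_t)/Q(\zeta_t)|\le1/T.$$

For every sample time and every $c\in T^{-1}\mathbb Z\cap[-T,T]$, record the signs at $\zeta_t$ of
$$|Q|^2-e^{-2T^3},\qquad\operatorname{Re}(\tilde H\overline Q)-c|Q|^2,\qquad\operatorname{Im}(\tilde H\overline Q)-c|Q|^2.$$
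Do this for each of the $N$ coordinates. After clearing denominators, these are the signs of $O(T^5)$ polynomials in $\xi\in\mathbb R^d$ of degree at most $T^4m$. By Lemma 2.2 there are at most $(CT^9m)^d$ sign vectors.

For each coordinate, the signs determine the reliable times, and determine that coordinate of $u_y$ at those times to within $O(1/T)$. Since $X$ is bounded on $\Lambda$, they determine $u_y$ on all of $[-T,T]$ to within $O(1/T)$.

Record also $\Omega$, the $N$ formula indices, and $s$ to precision $1/T$. This divides $A_T$ into at most $2^{2J}T^Cm^d$ classes. Orbits in one class are $O(1/T)$-close on $[-T+1,T-1]$, an interval of length $2T-2$. Lemma 2.1 gives
$$h_\mu\le\frac{\log2}L+\frac d2(\ell+5\varepsilon).$$
Since $L\geq1/\varepsilon$, letting $\varepsilon\to0$ proves $h_\mu\le(n-1)\pi/(2w)$. ∎

## 5. Sharpness

### 5.1. Equality in Theorem 3

Let $Y=\Gamma\backslash\mathbb H^m$ be a closed hyperbolic manifold, $m\geq2$. Use the hyperboloid model, with Lorentz product $[x,y]=\cosh d(x,y)$. Take a smooth embedding $F_0:Y\to\mathbb R^K$, and put
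$$F(x)=c_\lambda\int_{\mathbb H^m}e^{-\lambda[x,y]}F_0(y)\,dy,$$
where $c_\lambda$ normalizes the kernel to have integral $1$.

The map $F$ is real-analytic and $\Gamma$-invariant. It tends to $F_0$ in $C^1$ as $\lambda\to\infty$, so it embeds $Y$ for large $\lambda$. Then $(F,dF)$ embeds the unit tangent bundle, which has dimension $n=2m-1$, in $\mathbb R^{2K}$.

A geodesic $\gamma(t)=x\cosh t+v\sinh t$ satisfies
$$\operatorname{Re}[\gamma(s+i\tau),y]=\cos\tau\,[\gamma(s),y].$$
So the integral for $F(\gamma(t))$ converges locally uniformly in $|\operatorname{Im}t|<\pi/2$. All trajectories $(F\circ\gamma,(F\circ\gamma)')$ are thus holomorphic in a strip of width $w=\pi$. Liouville measure is ergodic and has entropy
$$m-1=\frac{(n-1)\pi}{2w}.$$
This completes the proof of Theorem 3. ∎

### 5.2. Single-valuedness alone does not exclude chaos

Consider Ramanujan's system with one constant added:
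$$\dot P=\frac{P^2-Q}{12}-3,\qquad\dot Q=\frac{PQ-R}3,\qquad\dot R=\frac{PR-Q^2}2.\tag{5.1}$$
Let $\omega_1,\omega_2$ solve $\ddot\omega=\omega/4$, with $\dot\omega_1\omega_2-\omega_1\dot\omega_2=1/(2\pi i)$, and put $\tau=\omega_1/\omega_2$. Ramanujan's identities for the Eisenstein series show that
$$P=\omega_2^{-2}E_2(\tau)-12\dot\omega_2/\omega_2,\qquad Q=\omega_2^{-4}E_4(\tau),\qquad R=\omega_2^{-6}E_6(\tau)$$
solves (5.1).

By uniformization of elliptic curves, these are all the solutions with $Q^3\neq R^2$. Each is single-valued on a component of $\{\operatorname{Im}\tau(t)>0\}$. The boundary of that component is natural, since $1728Q^3/(Q^3-R^2)=j(\tau)$. The remaining solutions are obtained by replacing $(E_2,E_4,E_6)$ with $(1,1,1)$ or $(0,0,0)$, and they are meromorphic. So no solution of (5.1) branches.

Now take
$$(\omega_1,\omega_2)^{\mathsf T}=\kappa\, g\,(ie^{t/2},e^{-t/2})^{\mathsf T},\qquad g\in SL_2(\mathbb R),\quad \kappa^2=-1/(2\pi).$$
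By the modular transformation laws, $(P,Q,R)(0)$ depends only on the class of $g$ in $SL_2(\mathbb Z)\backslash SL_2(\mathbb R)$. It determines that class, because $(Q,R)$ determines the lattice.

Thus (5.1) contains the modular geodesic flow. It has compact invariant sets of positive entropy, for example the geodesics coded by continued fractions with digits $1$ and $2$.

### 5.3. Capacity zero cannot be replaced by small dimension

Let $\Gamma$ be a Fuchsian Schottky group whose limit set has small Hausdorff dimension $\alpha>0$. The quotient of its domain of discontinuity is a compact Riemann surface. Meromorphic functions on this surface, with poles in the image of the lower half-plane, give an embedding $F:\Gamma\backslash\mathbb H^2\to\mathbb C^K$.

The 2-jet at $t=0$ of $F(g(ie^t))$ embeds
$$M=\Gamma\backslash\{g\in PSL_2(\mathbb C):g(i)\in\mathbb H^2\}$$
in $\mathbb C^{3K}$. Every trajectory of the diagonal flow is single-valued and meromorphic outside the preimage of the limit set, a closed set of dimension $\alpha$. The compact nonwandering set of the geodesic flow lies in $M$ and has positive entropy.

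### 5.4. Theorem 2 fails on general complex manifolds

For a cocompact lattice $\Gamma\subset SL_2(\mathbb C)$, the diagonal flow on $\Gamma\backslash SL_2(\mathbb C)$ is defined for all complex time and has positive entropy. So the embedding in projective space cannot simply be omitted.

## 6. Applications

A single horseshoe prevents almost every solution from being meromorphic, including solutions far from the horseshoe.

**Corollary 4.** *Let $X$ be holomorphic on a connected open set $U\subset\mathbb C^n$. Suppose it has a compact invariant set of positive entropy. Then the initial values whose solutions are meromorphic on $\mathbb C$ form a pluripolar set. In particular, they have Lebesgue measure zero in $\mathbb C^n$ and in $\mathbb R^n$.*

By Smale's theorem, this applies to any real-analytic system with a transverse homoclinic orbit to a hyperbolic periodic orbit.

*Proof.* Let $\sum a_j(x)t^j$ be one coordinate of the solution. Let $R_i(x)$ be the radius of the largest disc about $0$ in which it is meromorphic with at most $i$ poles. Hadamard's formula for radii of meromorphy states that
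$$\psi_p(x):=\limsup_{j\to\infty}\frac1{jp}\log\bigl|\det(a_{j+k+l}(x))_{0\le k,l<p}\bigr|=-\frac1p\sum_{i<p}\log R_i(x).$$
The $a_j$ are holomorphic and locally bounded by $C^{j+1}$. So the upper regularizations $\psi_p^*$ form a decreasing sequence of functions that are plurisubharmonic or identically $-\infty$. By [BT], $\psi_p^*=\psi_p$ outside a pluripolar set.

Suppose the meromorphic solutions form a non-pluripolar set. Then $\lim\psi_p^*=-\infty$ on a non-pluripolar set, and hence everywhere. Thus $R_i(x)\to\infty$ for every $x$, so all solutions are meromorphic. This contradicts Theorem 1. ∎

**Corollary 5.** *Let $Y\subset\mathbb C^K$ be a closed connected real-analytic $m$-manifold with any real-analytic Riemannian metric. If all unit-speed geodesics are meromorphic in $|\operatorname{Im}t|<a$, then the geodesic flow satisfies*
$$h_{\rm top}\le\frac{(m-1)\pi}{2a}.$$
*If they are meromorphic on $\mathbb C$, then all Lyapunov exponents vanish Liouville-almost everywhere, $\pi_1(Y)$ has subexponential growth, and $Y$ is rationally elliptic when it is simply connected.*

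*Proof.* Apply Theorem 3 to the unit tangent bundle in $\mathbb C^{2K}$, and use the variational principle. The last three statements are standard consequences of zero entropy, by Pesin's formula and the theorems of Dinaburg, Gromov and Paternain; see [P]. ∎

Since an entire Grauert tube is Stein, this includes the rational ellipticity theorem of [C].

Fixed singularities can allow chaos. The monodromy of the sixth Painlevé equation has positive entropy along non-elementary loops [IU, CL]. This is consistent with Theorem 2, since its solutions can branch infinitely at the fixed singularities. Theorem 3 limits such behaviour for arbitrary equations.

**Corollary 6.** *Let $dy/dz=F(z,y)$ be holomorphic on $A\times\mathbb C^n$, where $A=\{r_1<|z|<r_2\}$ and $0\le r_1<1<r_2\le\infty$. Suppose its solutions continue meromorphically along every path in $A$. Let $K$ be a compact set of initial values at $z=1$ whose solutions have no poles along the unit circle. Suppose the monodromy $\mathcal M$ around that circle satisfies $\mathcal M(K)=K$. Then*
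$$h_{\rm top}(\mathcal M|_K)\le\frac{2\pi^2n}{\log(r_2/r_1)}.$$
*In particular, this entropy is zero around an isolated fixed singularity ($r_1=0$), whether regular or irregular.*

*Proof.* Put $z=e^{2\pi it}$, and apply Theorem 3 on $M=S^1\times\mathbb C^n$. This manifold has real dimension $2n+1$, and the strip has width $\log(r_2/r_1)/(2\pi)$. ∎
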